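\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dc}{\Delta_{\mathscr C}}
\newcommand{\nc}[1]{\|#1\|_{\mathscr C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Kolmogorov's uniform limit theorem over convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Kolmogorov's uniform limit theorem for the class of all convex
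subsets of $\R^d$. For every probability law $F$, the convolution power
$F^n$ is within $C(d^2/n)^{1/3}$ of an infinitely divisible law, uniformly
over convex sets, with a universal constant $C$. No moments are assumed.
The approximating law is a shifted accompanying law, and the exponent $1/3$
is optimal for such laws. For symmetric $F$ no shift is needed and the error
is at most $Cd/\sqrt n$, again with the optimal power of $n$.

We also locate the dimension threshold up to a logarithmic factor. The
worst-case error of infinitely divisible approximation tends to zero when
$d=o(n/\log^4n)$ and is at least $1/20$ when $d\ge4n$.

The proof uses random swaps with independent copies to expose a Rademacher
sum inside an arbitrary sum. Convexity shows that this Rademacher sum absorbs
translations and small centered perturbations, even when it is far from
Gaussian.
\end{abstract}

\noindent\emph{MSC:} Primary 60F05, 60E07; secondary 60E15, 60G50.\\
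\emph{Keywords:} uniform limit theorem, infinitely divisible approximation,
accompanying laws, convex sets, dependence on dimension, anti-concentration.

\section{Introduction and main results}

Approximating a sum of $n$ i.i.d.\ terms by an infinitely divisible law, with
an error bound that does not depend on the law of the terms, is a problem
that goes back to Kolmogorov. For distribution functions on the line he
obtained the rate $n^{-1/5}$ \cite{k56} and later $n^{-1/3}$ \cite{k63}.
Le Cam~\cite{lecam} and Ibragimov and Presman~\cite{ip} reached $n^{-1/3}$
with a shifted accompanying law. Arak found the optimal order $n^{-2/3}$ over
all infinitely divisible laws, see \cite{arak,az}. Presman~\cite{presman}
extended the rate $n^{-1/3}$ to distribution functions in $\R^d$, with a
constant depending on $d$.

The class of test sets matters. The theorem is false in total variation,
already on the line \cite{z91}. Extensions to polyhedra have constants that
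depend on the number of faces \cite{gz}. Between polyhedra and Borel sets
lies the class of all convex sets, which is the standard affine invariant
class in the multivariate central limit theorem. For this class, the
available estimates assume moments or have constants that depend on the law
of the summands. To our knowledge, whether Kolmogorov's theorem holds over
convex sets has remained open in every dimension $d\ge2$, even without a rate.

We show that it holds. Theorem~\ref{thm:main} gives Presman's rate for all
convex sets, with an explicit power of the dimension, and shows that the
dimension may be nearly as large as the sample size.
Theorem~\ref{thm:sym} gives a faster rate for symmetric laws.
Theorem~\ref{thm:lower} gives lower bounds for both powers of $n$ and for the
range of dimensions. The method grows out of Zhilova's proof of a
dimension-free Berry--Esseen inequality over convex sets \cite{zhilova}.

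For the class $\mathscr C$ of convex Borel subsets of $\R^d$ and two laws
$G,H$, let
\[
 \dc(G,H)=\sup\nolimits_{K\in\mathscr C}|G(K)-H(K)|.
\]
Products and powers of measures are convolutions, $\delta_a$ is the unit mass
at $a$, and $e(tF)=e^{-t}\sum_{k\ge0}t^kF^k/k!$ is the compound Poisson law.
The \emph{accompanying law with shift $a$} is the infinitely divisible law
\[
 D_{n,a}(F)=\delta_{na}\,e(nF\delta_{-a}).
\]
It is the law of $X_1+\dots+X_N+(n-N)a$, where the $X_i$ are i.i.d.\ with law
$F$ and $N\sim\Poi(n)$ is independent of them. The letters $c,C$ denote
positive universal constants.

\subsection{Uniform approximation over convex sets}

\begin{theorem}[Arbitrary laws]\label{thm:main}
For all $n,d\ge1$ and every probability law $F$ on $\R^d$, there is
$a\in\R^d$ such that
\begin{equation}\label{eq:main}
 \dc\big(F^n,D_{n,a}(F)\big)\le C\min\left\{
 \Big(\frac{d^2}{n}\Big)^{1/3},\
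 \Big(\frac dn\Big)^{1/4}+\Big(\frac{d\log^4(2n)}{n}\Big)^{1/3}\right\}.
\end{equation}
\end{theorem}

The law $F$ may be discrete, heavy-tailed or degenerate, and it may depend on
$n$. The first bound gives the order $n^{-1/3}$ in each fixed dimension. The
second tends to zero whenever $d=o(n/\log^4n)$.

\begin{theorem}[Symmetric laws]\label{thm:sym}
For all $n,d\ge1$ and every symmetric probability law $F$ on $\R^d$,
\[
 \dc\big(F^n,e(nF)\big)\le Cd/\sqrt n,\qquad
 \dc\big(F^n,F^{n+1}\big)\le Cd/\sqrt n.
\]
\end{theorem}

\subsection{Lower bounds}

\begin{theorem}[Lower bounds from lattice laws and the moment curve]
\label{thm:lower}
Let $n,d\ge1$.

\smallskip\noindent\textup{(i)} There is a law $F$ on $\R^d$ such that
$\dc(F^n,D_{n,a}(F))\ge10^{-6}\min\{1,(d/n)^{1/3}\}$ for every $a\in\R^d$.

\smallskip\noindent\textup{(ii)} There is a symmetric law $F$ on $\R^d$ for
which both distances in Theorem~\ref{thm:sym} are at least $c/\sqrt n$.

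\smallskip\noindent\textup{(iii)} If $d\ge4n$, there is a law $F$ on $\R^d$
such that $\dc(F^n,D)>1/20$ for every infinitely divisible law $D$.
\end{theorem}

For $d=1$, the orders in (i) and (ii) are classical, see \cite{ip,az}. The
proofs are in Appendix~\ref{app:lower}.

\subsection{Discussion of the dimension threshold}

The quantity in Kolmogorov's problem is
\[
 \mathcal K(n,d)=\sup_F\ \inf_{D\text{ infinitely divisible}}\ \dc(F^n,D).
\]
By Theorems~\ref{thm:main} and~\ref{thm:lower}(iii), $\mathcal K(n,d)\to0$
for $d=o(n/\log^4n)$, and $\mathcal K(n,d)\ge1/20$ for $d\ge4n$.

Normal approximation over convex sets fails much earlier. The simplex example
of \cite{zhilova} has bounded coordinates and an error of order
$\min\{1,d/\sqrt n\}$, which comes from third cumulants. The accompanying law
of a centered $F$ has the same third cumulants as $F^n$, so it does not meet
this obstruction. Its error comes from changing the number of summands by
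about $\sqrt n$. Heuristically, this moves the normalized sum by $n^{-1/4}$ in
each direction, and convex sets have Gaussian perimeter at most of order
$d^{1/4}$. The product is the term $(d/n)^{1/4}$ in \eqref{eq:main}.

Two questions are not settled here. For accompanying laws, we do not
determine the joint order in $n$ and $d$, which lies between
Theorem~\ref{thm:lower}(i) and \eqref{eq:main}. For general infinitely
divisible laws and fixed $d\ge2$, we do not know whether Arak's order
$n^{-2/3}$ is attained over convex sets.

\subsection{Related work on convex sets and comparison with our results}

Presman's theorem \cite{presman} is the closest earlier result. It gives
$c(d)n^{-1/3}$ for the laws $D_{n,a}(F)$ over lower orthants.
Theorem~\ref{thm:main} replaces orthants by all convex sets and $c(d)$ by
$Cd^{2/3}$.

For symmetric laws, Zaitsev~\cite{z92} obtained the rate $n^{-1/2}$ for
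multivariate distribution functions. G\"otze and Zaitsev~\cite{gz} obtained
$c(m)n^{-1/2}$ for polyhedra with $m$ faces. Such a polyhedron is a linear
preimage of a convex subset of $\R^m$, so Theorem~\ref{thm:sym} contains this
bound with $c(m)=Cm$. Over all convex sets, Zaitsev~\cite{z23} proved
$\dc(F^n,F^{n+1})\le c(F)/\sqrt n$ for every $F$ that is not carried by a
hyperplane missing the origin. Theorem~\ref{thm:sym} removes the dependence
on $F$ in the symmetric case.

Zhilova~\cite{zhilova} and Ling~\cite{ling} proved Berry--Esseen inequalities
over convex sets with dimension-free constants, under moment assumptions. We
take the plan of the proof from \cite{zhilova}. There, random swaps reduce a
general sum to a Rademacher sum on a frame. The frame is split into two
blocks, one block is moved by a Wasserstein coupling, and convexity bounds the
cost of the move using the other block. That argument relies on the absorbing
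block being close to a Gaussian. Without moments no such block exists. Our
main new step is to prove the absorption directly for Rademacher sums whose
vectors have arbitrary lengths.

The estimates for these sums are of Littlewood--Offord type. Related bounds
are known for polytopes \cite{ost} and, in fixed dimension, for sets in convex
position \cite{fks,gk}. Our bound with the factor $d^{1/4}$ is a discrete
counterpart of the Gaussian perimeter bounds of Ball~\cite{ball} and
Nazarov~\cite{nazarov}. A counterpart on the ternary cube appears in
\cite{bbh}.

Several auxiliary steps adapt known ideas. Separating rare large summands from
centered small ones is due to Kolmogorov and Le Cam. Our affine normalization
is a symmetrized M-estimator of scatter \cite{maronna,sto}. The trimming
lemma is a variational form of the outlier removal of Dunagan and
Vempala~\cite{dv}, and the chaining bound follows Rudelson and
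Vershynin~\cite{rv}. The Wasserstein lemma is a variant of the bounds in
\cite{zhai,emz,fsww}, proved by stochastic localization as in \cite{emz}.

\subsection{Proof outline and organization of the paper}

\paragraph*{Rademacher sums.}
Section~\ref{sec:rad} bounds the mass that a Rademacher sum gives to a thin
shell around a convex set (Proposition~\ref{prop:shell}) and the effect of a
translation (Proposition~\ref{prop:transl}). Both bounds depend only on the
vectors truncated to unit length.

\paragraph*{Independent summands.}
Section~\ref{sec:ind} chooses coordinates in which the truncated differences
of the summands are isotropic, and transfers these bounds to $F^k$ by random
swaps. It then gives two estimates for the effect of changing the number of
bounded centered summands (Propositions~\ref{prop:w1} and~\ref{prop:iso}).

\paragraph*{Upper bounds.}
Section~\ref{sec:main} splits $F$ into a bounded part and a rare part. The
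number of rare summands is nearly Poisson. A change in the number of bounded
summands of one block is absorbed by the other block. The two estimates of
Section~\ref{sec:ind} give the two bounds in \eqref{eq:main}.
Section~\ref{sec:sym} iterates the first argument for symmetric laws.

\paragraph*{Appendices.}
Appendix~\ref{app:lower} proves the lower bounds, and Appendix~\ref{app:w2}
proves the Wasserstein lemma.

\section*{Notation}

We write $|x|$ for the Euclidean norm, and $\|\cdot\|$ and
$\|\cdot\|_{\mathrm F}$ for the operator and Frobenius norms. The vector $Z_H$
is centered Gaussian with covariance $H$, and $W_1,W_2$ are the Wasserstein
distances. Distances between random vectors are distances between their laws.
The $\eps_i$ are independent Rademacher variables, independent of all other
randomness. A law is \emph{regular} if it has a density and compact support.

For a finite signed measure $\mu$, let
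$\nc\mu=\sup_{K\in\mathscr C}|\mu(K)|$. This norm is invariant under
invertible affine maps, and $\nc{\mu G}\le\nc\mu$ for every law $G$. The mass
of a convex Borel set is the supremum of the masses of its compact convex
subsets, by inner regularity and by taking convex hulls. Hence it suffices to
bound $\dc$ on nonempty compact convex sets.

For such a set $K$, let $g(y)$ be the distance from $y$ to $K$. Let
$\nu(y)=\nabla g(y)$, a unit vector, for $y\notin K$, and let $\nu(y)=0$ for
$y\in K$. Then $\nu$ is a subgradient of the convex function $g$:
\begin{equation}\tag{G}\label{eq:sub}
 g(y+w)\ge g(y)+\ip{\nu(y)}w,\qquad y,w\in\R^d.
\end{equation}

We use the matrix Chernoff inequality \cite[Theorem 1.1]{tropp} in the
following form. If $Q_i$ are independent $d\times d$ matrices with
$0\preceq Q_i\preceq I_d$ and $\sum_i\E Q_i=\mu I_d$, then
\begin{equation}\tag{M}\label{eq:chernoff}
 \P\Big(\tfrac\mu2I_d\preceq{\textstyle\sum_iQ_i}\preceq\tfrac{3\mu}2I_d\Big)
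 \ge1-2de^{-c\mu}.
\end{equation}

\section{Anti-concentration for Rademacher sums over convex sets}
\label{sec:rad}

Throughout this section, $v_1,\dots,v_k\in\R^d$ are deterministic, and
\[
 L_i=\max\{1,|v_i|\},\qquad u_i=v_i/L_i,\qquad
 M={\textstyle\sum_iu_iu_i^T},\qquad \lambda I_d\preceq M\preceq3\lambda I_d.
\]
We put
\[
 Y={\textstyle\sum_i\eps_iv_i},\qquad Y^i=Y-2\eps_iv_i,\qquad
 \Lambda=\min\{\sqrt d,\ \log^{3/2}(2k)\}.
\]
Since $\Lambda\ge1/2$, the two propositions below are trivial for
$0<\lambda<1$. We therefore assume $\lambda\ge1$, which gives
$d\le\tr M\le k$.

\subsection{Signed squares and biased flips}

\begin{lemma}[Signed squares]\label{lem:chain}
Let $\phi(s)=s|s|$ and
$\Xi=\sup_{|\theta|\le1}\sum_i\eps_i\phi(\ip\theta{u_i})$. Then $\Xi\ge0$ and
$\E\Xi\le C\Lambda\sqrt\lambda$.
\end{lemma}
\begin{proof}
The process vanishes at $\theta=0$, so $\Xi\ge0$. Let
$\|\theta\|_*=\max_i|\ip\theta{u_i}|\le|\theta|$. Since
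$|\phi(s)-\phi(t)|\le(|s|+|t|)|s-t|$, the process has subgaussian increments
for the metric $2\sqrt{3\lambda}\,\|\theta-\theta'\|_*$. Let $N(s)$ be the
covering number of the Euclidean unit ball by $\|\cdot\|_*$-balls of radius
$s\le1$. The volume bound gives $\log N(s)\le d\log(3/s)$. The dual Sudakov
inequality \cite[Section 3.3]{lt} gives
\[
 \log N(s)\le Cs^{-2}\big(\E\|Z_{I_d}\|_*\big)^2\le Cs^{-2}\log(2k).
\]
By Dudley's bound, $\E\Xi\le C\sqrt\lambda\int_0^1\sqrt{\log N(s)}\,ds$. The
first estimate alone bounds the integral by $C\sqrt d$. The first estimate on
$(0,1/d)$ and the second on $(1/d,1)$ bound it by $C\log^{3/2}(2k)$.
\end{proof}

The next lemma gives flip rates that produce a prescribed drift and almost
preserve the law of the signs.

\begin{lemma}[Biased flips]\label{lem:flip}
Suppose $\max_i|v_i|\le1$. For $h\in\R^d$, let
$c_i=1-\eps_i\ip{v_i}{M^{-1}(Y+h)}$. Then $|c_i|\le1+k+|h|$ and
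$\sum_ic_i(Y^i-Y)=2h$. For every $\Psi:\R^d\to[0,1]$,
\begin{equation}\label{eq:flip}
 \E\sum\nolimits_ic_i\big(\Psi(Y^i)-\Psi(Y)\big)
 \le2|h|/\sqrt\lambda+2\sqrt{2d}.
\end{equation}
If $\max_i|\ip{v_i}{M^{-1}h}|\le1/4$, then all $c_i$ lie in $[1/2,3/2]$ with
probability at least $1-2ke^{-\lambda/32}$.
\end{lemma}
\begin{proof}
The first two claims follow from $M=\sum_iv_iv_i^T\succeq I_d$. The matrix
$P_{il}=\ip{v_i}{M^{-1}v_l}$ is an orthogonal projection of rank $d$, and
$\sum_lP_{il}^2=P_{ii}\le1/\lambda$. With $t_i=\ip{v_i}{M^{-1}h}$,
\[
 c_i=1-P_{ii}-\eps_i\Big(t_i+\sum\nolimits_{l\ne i}P_{il}\eps_l\Big).
\]
Change the sign of $\eps_i$ in the term $\E c_i\Psi(Y^i)$. The left side of
\eqref{eq:flip} becomes
\[
 2\,\E\Big[\Psi(Y)\Big(\sum\nolimits_it_i\eps_i
 +\sum\nolimits_{i\ne l}P_{il}\eps_i\eps_l\Big)\Big].
\]
The two sums have second moments $\ip h{M^{-1}h}\le|h|^2/\lambda$ and
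$2\sum_{i\ne l}P_{il}^2\le2d$. This proves \eqref{eq:flip}. The last claim is
Hoeffding's inequality for $\sum_lP_{il}\eps_l$ and a union bound.
\end{proof}

\subsection{The mass of a thin shell}

\begin{proposition}[Shell bounds]\label{prop:shell}
For every nonempty compact convex set $K$ and every $r>0$,
\begin{equation}\label{eq:shell1}
 \P(0<g(Y)\le r)\le C\big(r\sqrt d+\Lambda\big)/\sqrt\lambda.
\end{equation}
If $\max_i|v_i|\le1$, then also
\begin{equation}\label{eq:shell2}
 \P(0<g(Y)\le r)\le C\big(rd^{1/4}+\log^{3/2}(2k)\big)/\sqrt\lambda.
\end{equation}
\end{proposition}
\begin{proof}
Let $E=\{0<g(Y)\le r\}$, $w_i=-\eps_iu_i$ and $\alpha_i=\ip{\nu(Y)}{w_i}$, so
that $Y^i=Y+2L_iw_i$. On $E$ the vector $\nu(Y)$ has unit length, and
\begin{equation}\label{eq:outward}
 \sum\nolimits_i(\alpha_i)_+^2
 =\tfrac12\sum\nolimits_i\alpha_i^2+\tfrac12\sum\nolimits_i\phi(\alpha_i)
 \ge\tfrac12(\lambda-\Xi).
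\end{equation}

Define $\chi_r:\R\to\R$ by $\chi_r(0)=0$ and
$\chi_r'(t)=\min\{t_+/(2r),1\}$. The function $G=\chi_r\circ g$ is convex and
differentiable, with $\nabla G=\chi_r'(g)\nu$ and $|\nabla G|\le1$. Put
$b_i=\ip{w_i}{\nabla G(Y)}$ and $b_i'=\ip{w_i}{\nabla G(Y^i)}$. Convexity
gives $b_i'\ge b_i$. For an odd function $f$, changing the sign of $\eps_i$
gives
\[
 \E[f(b_i')-f(b_i)]=2\,\E\big[\eps_if(\ip{u_i}{\nabla G(Y)})\big].
\]
With $f(s)=s$ and $f=\phi$, this yields
\begin{equation}\label{eq:energy}
 \E\sum\nolimits_i(b_i'-b_i)\le2\,\E\big|{\textstyle\sum_i\eps_iu_i}\big|
 \le2\sqrt{3\lambda d},\qquad
 \E\sum\nolimits_i\big(\phi(b_i')-\phi(b_i)\big)\le2\,\E\Xi.
\end{equation}
All terms in both sums are nonnegative.

Suppose that $E$ occurs and $\alpha_i>0$. By \eqref{eq:sub},
$g(Y^i)\ge g(Y)+2\alpha_i$. Monotonicity of subgradients gives
$\ip{\nu(Y^i)}{w_i}\ge\alpha_i$. Therefore $b_i\ge0$ and
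\[
 b_i'-b_i\ge\alpha_i\big[\chi_r'(g(Y)+2\alpha_i)-\chi_r'(g(Y))\big]
 \ge\alpha_i\min\{\alpha_i/r,\,1/2\}.
\]
If $\alpha_i\ge r/2$, it follows that
$\alpha_i^2\le4(\phi(b_i')-\phi(b_i))$. If $\alpha_i<r/2$, it follows that
$\alpha_i^2\le r(b_i'-b_i)$. Let
\[
 \Theta=\Ind_E\sum\nolimits_i\alpha_i^2\,\Ind_{\{0<\alpha_i<r/2\}}.
\]
Then \eqref{eq:outward} and \eqref{eq:energy} give
\begin{equation}\label{eq:theta}
 \tfrac\lambda2\P(E)\le9\,\E\Xi+\E\Theta,\qquad
 \E\Theta\le2r\sqrt{3\lambda d}.
\end{equation}
Lemma~\ref{lem:chain} now gives \eqref{eq:shell1}.

For \eqref{eq:shell2}, it suffices to improve the second bound in
\eqref{eq:theta} to $Cr\sqrt\lambda\,d^{1/4}$. Let
$R=\sqrt\lambda\,d^{-1/4}$. We may assume $r\le R$ and
$\lambda\ge96\log(2k)$, since \eqref{eq:shell2} is trivial otherwise. The
function $\psi=\chi_r-\chi_R$ is nondecreasing with values in $[0,R]$. Let
$\Psi=\psi\circ g$. The function $\chi_r$ is convex with $\chi_r''=1/(2r)$ on
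$(0,2r)$, and $\chi_R''\le1/(2R)$. By \eqref{eq:sub},
\begin{align*}
 \Psi(Y^i)-\Psi(Y)&\ge\psi(g(Y)+2\alpha_i)-\psi(g(Y))\\
 &\ge2\psi'(g(Y))\alpha_i
 +\frac{\alpha_i^2}{r}\Ind_E\Ind_{\{0<\alpha_i<r/2\}}-\frac{\alpha_i^2}R.
\end{align*}
Take the rates $c_i$ of Lemma~\ref{lem:flip} with $h=0$. They satisfy
$\sum_ic_i\alpha_i=0$. When all $c_i$ lie in $[1/2,3/2]$, we get
\[
 \frac{\Theta}{2r}\le\sum\nolimits_ic_i\big(\Psi(Y^i)-\Psi(Y)\big)
 +\frac{9\lambda}{2R}.
\]
The complementary event has probability at most $(2k)^{-2}$. On it,
$\Theta/(2r)\le kR$, and the sum is at most $2k^2R$ in absolute value. Applying
\eqref{eq:flip} to $\Psi/R$ gives
\[
 \frac{\E\Theta}{2r}\le2\sqrt{2d}\,R+\frac{9\lambda}{2R}+R
 \le C\sqrt\lambda\,d^{1/4}.\qedhere
\]
\end{proof}

\subsection{Comparison under translation}

\begin{proposition}[Translation bounds]\label{prop:transl}
For every $h\in\R^d$,
\begin{equation}\label{eq:transl}
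 \dc(Y+h,Y)\le\frac{C}{\sqrt\lambda}
 \min\big\{|h|+\sqrt d,\ |h|\sqrt d+\Lambda\big\}.
\end{equation}
\end{proposition}
\begin{proof}
It suffices to bound $\P(Y+h\in K)-\P(Y\in K)$ from above for compact convex
$K$, because the reverse bound follows on replacing $(K,h)$ by $(K-h,-h)$.
This difference is at most $\P(0<g(Y)\le|h|)$, so \eqref{eq:shell1} gives the
second bound.

For the first bound, let $G_0=g$ and $G_1=(g-1)_+$. These functions are convex,
with subgradients $G_0'=\nu$ and $G_1'=\nu\Ind_{\{g>1\}}$. Let
$f=1-G_0+G_1=(1-g)_+$. Write $h=\sum_it_iu_i$ with $t_i=\ip{u_i}{M^{-1}h}$, so
that $|t|\le|h|/\sqrt\lambda$.

Fix $x\in\R^d$ and $G\in\{G_0,G_1\}$. Let $y_i^\pm$ be the value of $x+Y$ with
$\eps_i$ set to $\pm1$, and let $s_i^\pm=\ip{u_i}{G'(y_i^\pm)}$. Since
$y_i^+-y_i^-=2L_iu_i$, convexity gives
\[
 s_i^-\le\frac{G(y_i^+)-G(y_i^-)}{2L_i}\le s_i^+.
\]
The middle term is thus within $(s_i^+-s_i^-)/2$ of $(s_i^++s_i^-)/2$. Taking
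expectations,
\[
 \Big|\E\ip{u_i}{G'(x+Y)}-L_i^{-1}\E[\eps_iG(x+Y)]\Big|
 \le\E\big[\eps_i\ip{u_i}{G'(x+Y)}\big].
\]
After multiplication by $|t_i|$ and summation, the right side is at most
$\E|\sum_i|t_i|\eps_iu_i|\le|t|$. Subtracting the estimates for $G_1$ and
$G_0$, and using $0\le f\le1$, gives
\[
 \big|\E\ip h{G_1'(x+Y)-G_0'(x+Y)}\big|
 \le\Big|\E\Big[f(x+Y)\sum\nolimits_i\frac{t_i\eps_i}{L_i}\Big]\Big|+2|t|
 \le3|t|.
\]
Integration over $x=sh$, $0\le s\le1$, gives
$|\E f(Y+h)-\E f(Y)|\le3|h|/\sqrt\lambda$. Finally,
$\Ind_K\le f\le\Ind_K+\Ind_{\{0<g\le1\}}$, and \eqref{eq:shell1} with $r=1$
completes the proof.
\end{proof}

\section{Bounds for independent summands}\label{sec:ind}

\subsection{Affine normalization and random swaps}

For independent $X,\tilde X$ with law $F$, put
\[
 D=(X-\tilde X)/2,\qquad U=D/\max\{1,|D|\}.
\]
The law of $U$ does not change when $F$ is translated.

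\begin{lemma}[Normalization without moments]\label{lem:position}
Let $F$ be regular and $0<q\le1/4$. After an invertible linear change of
coordinates,
\begin{equation}\label{eq:position}
 \E UU^T=(q/d)I_d,
\end{equation}
and some closed ball of radius $4$ has $F$-mass at least $1-q$. If $F$ is
symmetric, the ball can be centered at the origin.
\end{lemma}
\begin{proof}
Let $\rho(t)=t$ for $0\le t\le1$ and $\rho(t)=1+\log t$ for $t\ge1$. For
$P\succ0$, consider
\[
 J(P)=\E\rho(D^TPD)-(q/d)\log\det P.
\]
The vector $D$ has a density and compact support. Hence there is $\eta>0$ with
$\P(|\ip D\theta|\ge\eta)\ge3/4$ for all unit vectors $\theta$. If $p_+$ and
$p_-$ are the largest and smallest eigenvalues of $P$, then
\[
 J(P)\ge\tfrac34\log_+(\eta^2p_+)-q\log_+p_++(q/d)\log_+(1/p_-).
\]
Thus $J(P)\to\infty$ as $p_+\to\infty$ or $p_-\to0$, and $J$ has a minimizer.
At the minimizer, $\E[\rho'(D^TPD)DD^T]=(q/d)P^{-1}$. Since
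$\rho'(t)=\min\{1,1/t\}$, the map $P^{1/2}$ gives \eqref{eq:position}.

In the new coordinates, $\P(|X-\tilde X|>2)\le\E|U|^2=q$. By Fubini's theorem,
some ball of radius $2$, with center $x_0$, has mass at least $1-q$. If $F$ is
symmetric, this ball meets its reflection, since both have mass above $1/2$.
Hence $|x_0|\le2$, and the centered ball of radius $4$ contains it.
\end{proof}

We now use the random swaps of \cite{zhilova}. For independent pairs
$(X_i,\tilde X_i)$ as above, exchanging the two members of each pair with
probability $1/2$ shows that
\begin{equation}\label{eq:swap}
 \sum_{i=1}^kX_i\overset{\mathrm d}{=}T+\sum_{i=1}^k\eps_iD_i,\qquad
 T=\sum_{i=1}^k\frac{X_i+\tilde X_i}2,\quad D_i=\frac{X_i-\tilde X_i}2.
\end{equation}

\begin{proposition}[Transfer by random swaps]\label{prop:swap}
Suppose $k\,\E UU^T=\mu I_d$ with $\mu>0$. Then \eqref{eq:shell1} and
\eqref{eq:transl} hold with $Y$ of law $F^k$ and with $\mu$ in place of
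$\lambda$. If $F$ is supported in the unit ball, so does \eqref{eq:shell2}.
\end{proposition}
\begin{proof}
We may assume $\mu\ge1$, so that $d\le k$. Condition on the pairs in
\eqref{eq:swap}. On the event in \eqref{eq:chernoff} for $Q_i=U_iU_i^T$,
Propositions~\ref{prop:shell} and~\ref{prop:transl} apply with $v_i=D_i$,
$\lambda=\mu/2$, and the set $K-T$. The complementary event has probability at
most
\[
 \min\{1,2de^{-c\mu}\}\le C\sqrt{\log(2d)/\mu}\le C\Lambda/\sqrt\mu.\qedhere
\]
\end{proof}

\subsection{Changing the number of summands in Wasserstein distance}

The following lemma allows any covariance and has no logarithmic factor. Both
features are needed for the exact rate $n^{-1/3}$. Its proof is in
Appendix~\ref{app:w2}.

\begin{lemma}[Quadratic Wasserstein bound]\label{lem:w2}
If $\max_i|v_i|\le1$ and $H=\sum_iv_iv_i^T$, then
$W_2(\sum_i\eps_iv_i,Z_H)\le13\sqrt d$.
\end{lemma}

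\begin{proposition}[Arbitrary covariance]\label{prop:w1}
Let $A$ be a centered law supported in the unit ball. For all integers
$m,m'\ge0$,
\[
 W_1(A^m,A^{m'})\le\sqrt d\,\big(28+3|\sqrt m-\sqrt{m'}|\big).
\]
\end{proposition}
\begin{proof}
Let $j=m'-m>0$, and let $\Sigma$ be the covariance of $A$. If $m'>4m$, then
$W_1\le\sqrt j\le2(\sqrt{m'}-\sqrt m)$. So assume $m'\le4m$.

Represent $A^m$ by \eqref{eq:swap}, and let $S$ be an independent sum with law
$A^j$. Put $H=I_d+\sum_{i\le m}D_iD_i^T$. For a $1$-Lipschitz function $f$,
let $f_H(y)=\E[f(y+Z_H)\mid H]$. Conditionally on the pairs,
Lemma~\ref{lem:w2} and $\E|Z_{I_d}|\le\sqrt d$ allow us to replace
$\sum_i\eps_iD_i$ by $Z_H$ at a cost of $14\sqrt d$. Therefore
\[
 \Big|\int f\,dA^{m'}-\int f\,dA^m\Big|
 \le28\sqrt d+\big|\E[f_H(T+S)-f_H(T)]\big|.
\]
Gaussian integration by parts gives
$|\ip x{\nabla^2f_H(y)x}|\le|x|\ip x{H^{-1}x}^{1/2}$. Add the $j$ centered
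terms of $S$ one at a time. By Taylor's formula, the last term above is at
most $\frac j2(\E\tr\Sigma H^{-1})^{1/2}$.

Let $D_0$ be another independent copy of $D$. It has covariance $\Sigma/2$,
and $\ip{D_0}{H^{-1}D_0}\le1$. The Sherman--Morrison formula and the
exchangeability of $D_0,\dots,D_m$ give
\[
 \E\tr\Sigma H^{-1}=2\,\E\ip{D_0}{H^{-1}D_0}
 \le4\,\E\ip{D_0}{(H+D_0D_0^T)^{-1}D_0}\le\frac{4d}{m+1}.
\]
Hence $W_1\le28\sqrt d+j\sqrt{d/m}$, and $j/\sqrt m\le3(\sqrt{m'}-\sqrt m)$.
\end{proof}

\subsection{Changing the number of isotropic summands}

Proposition~\ref{prop:w1} is useful only for $d=o(\sqrt n)$. In higher
dimension we work directly with the distance to the convex set.

\begin{proposition}[Isotropic covariance]\label{prop:iso}
Let $A$ be a centered law supported in the unit ball, with covariance
$\sigma^2I_d$, $\sigma>0$. For integers $m,m'\in[n/20,n]$,
\[
 \dc(A^m,A^{m'})\le C\Big(\frac{|m-m'|\sqrt d}n\Big)^{1/2}
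 +\frac{C\log^{3/2}(2n)}{\sigma\sqrt n}.
\]
\end{proposition}
\begin{proof}
Let $j=m'-m>0$, $\lambda=n\sigma^2$ and $\ell=\log(2n)$. We may assume
$j\sqrt d\le n$ and $\lambda\ge C_0\ell^3$ for a large universal $C_0$. Since
$\sigma^2d\le1$, we then have $d\le n$, and $n$ is large. Let $X_i$ be i.i.d.\
with law $A$, and let $S_k=X_1+\dots+X_k$. Fix a compact convex set $K$, and
put
\[
 r=\max\{\sigma\sqrt j,\ d^{-1/4}\},\qquad
 \eta=(rd^{1/4}+\ell^{3/2})/\sqrt\lambda.
\]
With $\psi(t)=1-r^2/(r+t)^2$ for $t>-r$, define
\[
 \Psi=\psi\circ g,\qquad V=\psi'(g)\,\nu,\qquad
 \omega=\Ind_{\{g>0\}}(r+g)^{-2}.
\]
Then $0\le\Psi\le1$ and $\Ind_{K^c}-\Psi=r^2\omega$. For $m\le k\le m'$,
Proposition~\ref{prop:swap} applies with $\mu=k\sigma^2/2\ge\lambda/40$. By
\eqref{eq:shell2}, $\P(0<g(S_k)\le2^ir)\le C2^i\eta$ for $i\ge0$. Summing over
these dyadic shells gives
\begin{equation}\label{eq:omega}
 \E\,\omega(S_k)\le C\eta/r^2.
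\end{equation}

Convexity gives the one-sided Taylor bound
\begin{equation}\label{eq:taylor}
 \Psi(y+w)-\Psi(y)\ge\ip{V(y)}w-48\,\omega(y)\ip{\nu(y)}w^2,
 \qquad y,w\in\R^d.
\end{equation}
This is clear for $y\in K$. Otherwise let $t=g(y)$ and
$\alpha=\ip{\nu(y)}w$. If $\alpha\ge-(r+t)/2$, then
$\Psi(y+w)\ge\psi(t+\alpha)$ by \eqref{eq:sub}, and
$|\psi''|\le96/(r+t)^2$ between $t$ and $t+\alpha$. If $\alpha<-(r+t)/2$, the
left side is at least $-1$ and the right side is less than $-1$.

Fix $m<k\le m'$. Applying \eqref{eq:taylor} with $y=S_{k-1}$ and $w=X_k$ gives
\begin{equation}\label{eq:forward}
 \E\Psi(S_k)-\E\Psi(S_{k-1})\ge-C\sigma^2\eta/r^2.
\end{equation}
Applying it with $y=S_k$ and $w=-X_i$, and averaging over $i\le k$, gives
\[
 \E\Psi(S_k)-\E\Psi(S_{k-1})\le\E\ip{V(S_k)}{X_1}
 +\frac{48}k\E\Big[\omega(S_k)\big\|{\textstyle\sum_{i\le k}X_iX_i^T}\big\|\Big].
\]
By \eqref{eq:chernoff}, the matrix has norm at most $2\lambda$ outside an event
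of probability $n^{-4}$. Since $\omega\le n^2$, the last term is at most
$C\sigma^2\eta/r^2+Cn^{-2}$.

It remains to bound the drift. Let $k_1=\lfloor k/2\rfloor$ and $h=S_{k_1}$.
By exchangeability, $\E\ip{V(S_k)}{X_1}=\E\ip{V(S_k)}h/k_1$. Apply
\eqref{eq:swap} to the other $k-k_1$ summands. Then $S_k=h+T+Y$ with
$Y=\sum_i\eps_iD_i$, and $h$ is independent of the pairs. Let
$M=\sum_iD_iD_i^T$ and $\mu=(k-k_1)\sigma^2/2\ge\lambda/80$. Consider the event
\begin{equation}\label{eq:good}
 \tfrac\mu2I_d\preceq M\preceq\tfrac{3\mu}2I_d,\qquad
 \max\nolimits_i|\ip{D_i}{M^{-1}h}|\le1/4.
\end{equation}
Given pairs that satisfy the first condition, $\ip{D_i}{M^{-1}h}$ is a sum of
independent centered terms bounded by $C/\lambda$, with total variance at most
$C/\lambda$. By \eqref{eq:chernoff} and Bernstein's inequality,
\eqref{eq:good} fails with probability at most $Cne^{-c\lambda}\le n^{-4}$.

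Condition on $h$ and on the pairs, within \eqref{eq:good}, and take the rates
$c_i$ of Lemma~\ref{lem:flip}. With conditional probability at least
$1-n^{-4}$, they all lie in $[1/2,3/2]$. In that case \eqref{eq:taylor} and
$\sum_ic_i(Y^i-Y)=2h$ give
\[
 2\ip{V(S_k)}h\le\sum\nolimits_ic_i\big(\Psi(h+T+Y^i)-\Psi(h+T+Y)\big)
 +C\lambda\,\omega(S_k).
\]
We always have $|\ip{V(S_k)}h|\le2n^2$, and on \eqref{eq:good} we have
$\sum_i|c_i|\le3n^2$. So the exceptional events contribute at most $Cn^{-2}$.
By \eqref{eq:flip}, \eqref{eq:omega} and $\E|h|\le\sqrt{\lambda d}$,
\[
 \E\ip{V(S_k)}h\le C\big(\sqrt d+\lambda\eta/r^2\big).
\]
Together with \eqref{eq:forward}, this proves
\[
 |\E\Psi(S_k)-\E\Psi(S_{k-1})|\le C\big(\sqrt d/n+\sigma^2\eta/r^2\big).
\]

Sum over the $j$ values of $k$, and use $j\sigma^2\le r^2$. By
\eqref{eq:omega}, replacing $\Psi$ by $\Ind_{K^c}$ at the two ends costs
$C\eta$. Hence
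\[
 |\P(S_{m'}\in K)-\P(S_m\in K)|\le C\big(j\sqrt d/n+\eta\big).
\]
Finally, $j\sqrt d/n\le1$ and
$\eta\le(j\sqrt d/n)^{1/2}+C\ell^{3/2}/\sqrt\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Two reductions}

\begin{lemma}[Reduction to regular laws]\label{lem:regular}
It suffices to prove Theorems~\ref{thm:main} and~\ref{thm:sym} for regular
laws.
\end{lemma}
\begin{proof}
First, $\dc$ is lower semicontinuous under weak convergence. Let $G_j\to G$
and $H_j\to H$ weakly. For compact convex $K$ with closed $r$-neighborhood
$K_r$, the portmanteau theorem gives
\[
 G(K)\le\liminf_jG_j(K_r)\le\liminf_j\dc(G_j,H_j)+H(K_r).
\]
Let $r\downarrow0$ and exchange the roles of $G$ and $H$.

Given $F$, let $F_j$ be $F$ conditioned on the centered ball of radius $j$ and
convolved with the uniform law on the centered ball of radius $1/j$. For large
$j$ these laws are regular, they are symmetric if $F$ is, and they converge
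weakly to $F$. This proves the claim for Theorem~\ref{thm:sym}.

For Theorem~\ref{thm:main}, suppose that $\dc(F_j^n,D_{n,a_j}(F_j))\le\eta$
for all $j$. After doubling the constant, we may assume $\eta<1/2$. If
$|a_j|\to\infty$ along a subsequence, then the mass that $D_{n,a_j}(F_j)$
gives to any fixed ball has upper limit at most $\P(N=n)\le1/e$. This
contradicts the tightness of $(F_j^n)$. Hence a subsequence of $(a_j)$
converges to some $a$, and lower semicontinuity gives
$\dc(F^n,D_{n,a}(F))\le\eta$.
\end{proof}

The next lemma restates a known density ratio bound, see \cite{dw}.

\begin{lemma}[Binomial and Poisson counts]\label{lem:poi}
For $n\ge1$ and $0<p\le1$, we have $\Poi(np)=(1-p)\Bin(n,p)+pR$, where $R$ is
a probability law with mean $np$ and variance at most $2np$.
\end{lemma}
\begin{proof}
The case $p=1$ is trivial. For $p<1$, we check that the ratio of the binomial
mass to the Poisson mass is at most $1/(1-p)$. At $k=0$ it is at most $1$. For
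$1\le k\le n$, put $u=1-(k-1)/n$. Since
$\sum_{i<k}\log(1-i/n)\le n\int_u^1\log x\,dx$, the logarithm of the ratio is
\[
 \sum_{i<k}\log\Big(1-\frac in\Big)+(n-k)\log(1-p)+np
 \le-n\Big[u\log\frac u{1-p}-u+1-p\Big]-\log(1-p).
\]
The bracket is nonnegative. So $R$ is a probability law. Comparing moments
gives its mean $np$ and its variance $np(2-p)$.
\end{proof}

For a law $F$, define the signed measure
\[
 \mathcal E_{n,p}(F)=e(npF)-\big((1-p)\delta_0+pF\big)^n
 =\sum\nolimits_k\tau_{n,p}(k)F^k,\qquad \tau_{n,p}=\Poi(np)-\Bin(n,p).
\]
By Lemma~\ref{lem:poi}, $\tau_{n,p}=p(R-\Bin(n,p))$. Hence
\begin{equation}\label{eq:lecam}
 \nc{\mathcal E_{n,p}(F)}\le p.
\end{equation}
Also, $\dc(F^n,D_{n,a}(F))=\nc{\mathcal E_{n,1}(F\delta_{-a})}$. For $n\ge2$,
let $n_1=\lfloor n/2\rfloor$ and $n_2=\lceil n/2\rceil$. Both are at least
$n/3$. Replacing one block at a time gives
\begin{equation}\label{eq:blocks}
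 \mathcal E_{n,p}(F)=\Gamma_1\,\mathcal E_{n_1,p}(F)
 +\Gamma_2\,\mathcal E_{n_2,p}(F),\qquad
 \Gamma_1=e(n_2pF),\quad \Gamma_2=\big((1-p)\delta_0+pF\big)^{n_1}.
\end{equation}
Each $\Gamma_i$ is a mixture of powers of $F$, with a Poisson or binomial
exponent of mean at least $np/3$.

\subsection{The first bound}

\begin{proposition}[Removing the bounded part]\label{prop:step}
Let $F$ be regular and $0<q\le1/4$. There are $a\in\R^d$ and a regular law $B$
such that, for all $n\ge2$ and $0<p\le1$,
\[
 \nc{\mathcal E_{n,p}(F\delta_{-a})}\le C_1d\sqrt{\frac p{nq}}
 +\nc{\mathcal E_{n_1,pq}(B)}+\nc{\mathcal E_{n_2,pq}(B)}.
\]
Here $C_1\ge1$ is universal. If $F$ is symmetric, then $a=0$ and $B$ is
symmetric.
\end{proposition}
\begin{proof}
Use the coordinates of Lemma~\ref{lem:position}. Let $A$ be $F$ conditioned on
the ball from that lemma, and let $a$ be the mean of $A$. Translate by $-a$.
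Then $A$ is centered and supported in the centered ball of radius $8$. Since
$F\ge(1-q)A$, we can write
\begin{equation}\label{eq:split}
 F=(1-q)A+qB
\end{equation}
with a regular law $B$. If $F$ is symmetric, so are $A$ and $B$, and $a=0$.

Couple $A^m$ and $A^{m'}$ optimally for $W_1$, independently of a sum with law
$F^k$. Condition on the coupled pair and apply the first bound in
\eqref{eq:transl}, through Proposition~\ref{prop:swap} with $\mu=kq/d$.
Proposition~\ref{prop:w1} then gives
\[
 \nc{F^k(A^m-A^{m'})}\le\frac{Cd\,(1+|\sqrt m-\sqrt{m'}|)}{\sqrt{(k+1)q}}.
\]
This is trivial for $k=0$. A Poisson or binomial variable $J$ satisfies
$\E(J+1)^{-1}\le1/\E J$. Therefore
\begin{equation}\label{eq:absorb}
 \nc{\Gamma_i(A^m-A^{m'})}\le\frac{Cd\,(1+|\sqrt m-\sqrt{m'}|)}{\sqrt{npq}},
 \qquad i=1,2.
\end{equation}

Fix $i$, and put $s=n_ip(1-q)$ and $m_0=\lfloor s\rfloor$. By
\eqref{eq:split}, $F^k$ is the mixture of the laws $A^{J_k}B^{k-J_k}$ with
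$J_k\sim\Bin(k,1-q)$. Replacing $J_k$ by $m_0$ in the power of $A$ gives
\[
 \nc{\Gamma_i\big[F^k-A^{m_0}\big((1-q)\delta_0+qB\big)^k\big]}
 \le\frac{Cd}{\sqrt{npq}}\,\E\big(2+|\sqrt{J_k}-\sqrt s|\big).
\]
We sum this against $|\tau_{n_i,p}|\le p(R+\Bin(n_i,p))$, with $R$ from
Lemma~\ref{lem:poi}. If $k$ is drawn from either of these two laws, then $J_k$
has mean $s$ and variance at most $qs+2(1-q)s\le2s$. Thus
$\E|\sqrt{J_k}-\sqrt s|\le\E|J_k-s|/\sqrt s\le\sqrt2$. Moreover,
\[
 \sum\nolimits_k\tau_{n_i,p}(k)\big((1-q)\delta_0+qB\big)^k
 =\mathcal E_{n_i,pq}(B).
\]
It follows that
\[
 \nc{\Gamma_i\,\mathcal E_{n_i,p}(F)}\le\frac{Cpd}{\sqrt{npq}}
 +\nc{\Gamma_iA^{m_0}\mathcal E_{n_i,pq}(B)}.
\]
Drop the probability factor $\Gamma_iA^{m_0}$ and use \eqref{eq:blocks}.
\end{proof}

\begin{proof}[Proof of the first bound in \eqref{eq:main}]
Let $q=(d^2/n)^{1/3}$. We may assume that $F$ is regular and $q\le1/4$.
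Proposition~\ref{prop:step} with $p=1$, together with \eqref{eq:lecam}, gives
\[
 \dc(F^n,D_{n,a}(F))\le C_1d/\sqrt{nq}+2q=(C_1+2)q.\qedhere
\]
\end{proof}

\subsection{The second bound}

To use Proposition~\ref{prop:iso}, we trim the bounded part until none of its
points is large relative to its own covariance.

\begin{lemma}[Trimming]\label{lem:trim}
Suppose that a ball of radius $4$ has $F$-mass at least $1-q$, where
$0<q\le1/4$. Let $0<\gamma\le1$ and $\beta=q^{-1}\log(18/\gamma)$. Then
$F=(1-2q)A+2qB$ for laws $A$ and $B$, where the mean $a$ and the covariance
$\Sigma$ of $A$ satisfy
\[
 \ip{x-a}{(\Sigma+17\gamma I_d)^{-1}(x-a)}\le\beta(d+1)
 \qquad\text{for $A$-almost every }x.
\]
\end{lemma}
\begin{proof}
Center the ball at the origin, and let $F_0$ be the restriction of $F$ to it.
Write $\hat x=(1,x)\in\R^{d+1}$. For measurable $0\le w\le1$, let
$\mathcal M(w)=\gamma I_{d+1}+\int\hat x\hat x^Tw\,dF_0$. Its eigenvalues lie
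in $[\gamma,18]$. By weak-$*$ compactness, some $w$ minimizes
\[
 \log\det\mathcal M(w)-\beta(d+1)\int w\,dF_0.
\]
Comparison with the constant function $1$ gives
$\int(1-w)\,dF_0\le\beta^{-1}\log(18/\gamma)=q$. Hence the law $A$
proportional to $wF_0$ satisfies $F\ge(1-2q)A$.

For a Borel set $E$, differentiate the objective along $w(1-t\Ind_E)$ at
$t=0$. Since $E$ is arbitrary, we get
$\ip{\hat x}{\mathcal M(w)^{-1}\hat x}\le\beta(d+1)$ for $A$-almost every $x$.
For $\theta\in\R^d$, put $\hat\theta=(-\ip\theta a,\theta)$. Then
$\ip{\hat\theta}{\hat x}=\ip\theta{x-a}$. Since $|a|\le4$,
\[
 \ip{\hat\theta}{\mathcal M(w)\hat\theta}
 \le\ip\theta{\Sigma\theta}+17\gamma|\theta|^2.
\]
By Cauchy--Schwarz,
$\ip\theta{x-a}^2\le\beta(d+1)\ip\theta{(\Sigma+17\gamma I_d)\theta}$ for all
$\theta$, which is the claim.
\end{proof}

\begin{proof}[Proof of the second bound in \eqref{eq:main}]
Let $\ell=\log(2n)$ and $q=(d\ell^4/n)^{1/3}$, so that
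$\ell^2\sqrt{d/(nq)}=q$. We may assume that $F$ is regular and $q\le1/8$. In
particular, $d\le n$ and $n\ge100$. Use the coordinates of
Lemma~\ref{lem:position}. Apply Lemma~\ref{lem:trim} with $\gamma=n^{-4}$, so
that $1\le\beta\le C\ell/q$. Translate by $-a$, so that $A$ is centered.

Let $A_*$ be the convolution of $A$ with the uniform law on the $2d$ points
$\pm\sqrt{17\gamma d}\,e_j$, where the $e_j$ are the standard basis vectors.
Its covariance is $\Sigma_*=\Sigma+17\gamma I_d$. By Lemma~\ref{lem:trim},
$|\Sigma_*^{-1/2}x|\le3\sqrt{\beta d}$ for $A_*$-almost every $x$. After a
linear map, Proposition~\ref{prop:iso} applies with $\sigma^2=1/(9\beta d)$.
For $m,m'\in[n/20,n]$ it gives
\[
 \dc(A_*^m,A_*^{m'})\le C\big(|m-m'|\sqrt d/n\big)^{1/2}+Cq.
\]
For $m\le n$, the added noise moves a sum with law $A^m$ by a vector $h$ with
$|h|\sqrt d\le nd\sqrt{17\gamma}\le5$. Let $k=\lceil n/6\rceil$. The second
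bound in \eqref{eq:transl}, through Proposition~\ref{prop:swap} with
$\mu=kq/d$, gives
\[
 \nc{F^k(A^m-A_*^m)}\le C\ell^{3/2}\sqrt{d/(nq)}\le Cq.
\]
Consequently,
\begin{equation}\label{eq:absorb2}
 \nc{F^k(A^m-A^{m'})}\le C\big(|m-m'|\sqrt d/n\big)^{1/2}+Cq,
 \qquad m,m'\in[n/20,n].
\end{equation}

Now use \eqref{eq:blocks} with $p=1$. By Chebyshev's inequality, the exponent
of $F$ in $\Gamma_i$ is at least $k$ outside an event of probability $C/n$.
The law $F^{n_i}$ is the mixture of $A^{n_i-J}B^J$ with $J\sim\Bin(n_i,2q)$.
The law $e(n_iF)$ is the mixture of $A^{N'}B^{J'}$, with independent
$J'\sim\Poi(2qn_i)$ and $N'\sim\Poi((1-2q)n_i)$. By Lemma~\ref{lem:poi}, we can
couple these counts so that $\P(J\ne J')\le2q$, with $N'$ independent of
$(J,J')$.

The counts $n_i-J$ and $N'$ have the same mean, which lies in $[n/4,2n/3]$,
and their variances are at most $n$. Hence both lie in $[n/20,n]$ outside an
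event of probability $C/n$, and $\E|n_i-J-N'|^{1/2}\le(2n)^{1/4}$. Averaging
\eqref{eq:absorb2} gives
\[
 \nc{\Gamma_i\,\mathcal E_{n_i,1}(F)}\le C\big((d/n)^{1/4}+q+1/n\big),
 \qquad i=1,2.
\]
The sum of these two estimates is the required bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:sym}}\label{sec:sym}

For symmetric laws the shift in Proposition~\ref{prop:step} vanishes, so the
proposition can be applied again to the rare part.

\begin{proof}
By Lemma~\ref{lem:regular}, we consider only regular symmetric laws. Let
$q=1/48$ and $\kappa=2\sqrt{48}\,C_1$. We prove by induction on $n$ that
\[
 \nc{\mathcal E_{n,p}(F)}\le\kappa d\sqrt{p/n}
 \qquad\text{for all such $F$ and all }0<p\le1.
\]
For $n=1$ this follows from \eqref{eq:lecam}. For $n\ge2$,
Proposition~\ref{prop:step} and $n/3\le n_i<n$ give
\[
 \nc{\mathcal E_{n,p}(F)}\le\frac\kappa2d\sqrt{p/n}+2\kappa d\sqrt{3pq/n}
 =\kappa d\sqrt{p/n}.
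\]
The case $p=1$ is the first bound of the theorem.

For the second bound, let $x_n$ be the supremum of
$d^{-1}\sqrt{n+1}\,\nc{F^{n+1}-F^n}$ over regular symmetric $F$, for $n\ge0$.
It is finite. Take \eqref{eq:split} with $q=1/4$. Then
\[
 F^{n+1}-F^n=\tfrac34F^n(A-\delta_0)+\tfrac14F^n(B-\delta_0).
\]
Since $A$ is supported in the centered ball of radius $8$,
Proposition~\ref{prop:swap} and \eqref{eq:transl} bound the norm of the first
term by $Cd/\sqrt{n+1}$. The law $F^n$ is the mixture of $A^{n-J}B^J$ with
$J\sim\Bin(n,1/4)$, and $\E(J+1)^{-1}\le4/(n+1)$. Hence the norm of the second
term is at most
\[
 \frac d4\,\E\frac{x_J}{\sqrt{J+1}}
 \le\frac{d}{2\sqrt{n+1}}\max_{j\le n}x_j.
\]
Thus $x_n\le C+\frac12\max_{j\le n}x_j$ for every $n$, which gives $x_n\le2C$.
\end{proof}

\appendix

\section{Proofs of lower bounds}\label{app:lower}

We use the bound $(2et)^{-1/2}$ for the largest atom of $\Poi(t)$
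\cite[Proposition A.2.7]{bhj}.

\subsection{Lattice lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
Let $r=\min\{1,(d/n)^{1/3}\}$, $p=r/100$, and
$F=(1-p)\delta_0+(p/d)\sum_{j=1}^d\delta_{e_j}$.

Suppose first that $a=0$. The sum of the coordinates has law $\Bin(n,p)$ under
$F^n$ and $\Poi(np)$ under $D_{n,0}(F)$. By Barbour and Hall~\cite{bh}, the
total variation distance between these laws is at least
$\frac1{32}\min\{p,np^2\}$. Since $np\ge1/100$, this is at least $p/3200$. The
ratio of the two mass functions is unimodal, so the distance is attained on an
interval. The corresponding slab is convex and gives the bound $r/320000$.

Suppose next that $a_j\ne0$ for some $j$. Put $\theta=p/d\le1/100$ and
$s=\sqrt{n\theta}$. Under $D_{n,a}(F)$, coordinate $j$ has the law of
$N_1+(n-N_1-N_0)a_j$, with independent $N_1\sim\Poi(n\theta)$ and
$N_0\sim\Poi(n(1-\theta))$. Conditioning on $N_1$ shows that its atoms are at
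most $0.44/\sqrt n$. Under $F^n$, this coordinate has law $\Bin(n,\theta)$.

If $s\le1/2$, the binomial law has mass at least $3/4$ at zero, so a hyperplane
gives a difference of at least $0.3$. If $s>1/2$, Chebyshev's inequality puts
mass $3/4$ on at most $6s$ integers, so some atom is at least $1/(8s)$. Also
$0.44/\sqrt n\le0.044/s$. A hyperplane then gives a difference of at least
$0.08/s=0.8\sqrt{d/(nr)}\ge0.8r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
Let $F=(\delta_{e_1}+\delta_{-e_1})/2$. Take $x=e_1$ for even $n$ and $x=0$ for
odd $n$. Then $F^n(\{x\})=0$. By Stirling's formula,
$F^k(\{x\})\ge c/\sqrt{k+1}$ whenever $k-n$ is odd. This applies to $k=n+1$.
It also gives $e(nF)(\{x\})\ge c/\sqrt n$, because a $\Poi(n)$ variable $N$
satisfies $\P(N-n\text{ is odd},\ N\le10n)\ge1/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}(iii)}

\begin{proof}
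Let $z(t)=(t,t^2,\dots,t^{4n},0,\dots,0)\in\R^d$, and let $F$ be uniform on
$z(1),\dots,z(L)$ with $L=100n^2$. Any $4n$ of these points are linearly
independent. For an $n$-element set $I\subseteq\{1,\dots,L\}$, let
$z_I=\sum_{t\in I}z(t)$. Let $\mathcal V$ be the set of all $z_I$, and let
$\mathcal V_t=\{z_I:t\in I\}$. Then $F^n(\mathcal V)\ge0.99$ and
$F^n(\mathcal V_t)\le0.01$, and all atoms of $F^n$ are at most $0.01$.

The quantity $\sum_{t\in I'}\prod_{s\in I}(t-s)^2$ is an affine function of
$z_{I'}$. It vanishes for $I'=I$ and is positive otherwise. So every point of
$\mathcal V$ is an extreme point of the convex hull $K$ of $\mathcal V$, and
$K\setminus\mathcal V'$ is convex for every $\mathcal V'\subseteq\mathcal V$.

Suppose that $D$ is infinitely divisible and $\dc(F^n,D)\le0.05$. Testing on
$K$ and $K\setminus\mathcal V'$ gives
$|D(\mathcal V')-F^n(\mathcal V')|\le0.1$. Hence $D(\mathcal V)\ge0.89$ and
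$D(\mathcal V_t)\le0.11$. Testing on singletons shows that all atoms of $D$
are at most $0.06$.

An infinitely divisible law with an atom has no Gaussian part and has a finite
L\'evy measure \cite[Theorem 27.4]{sato}. Thus $D=\delta_be(\kappa G)$ with
$G(\{0\})=0$. The atom at $b$ gives $e^{-\kappa}\le0.06$, so $\kappa\ge2.8$.
The total variation distance between $\Poi(\kappa)$ and its shift by one
equals its largest atom. So the total variation distance between $D$ and $DG$
is at most $(2e\kappa)^{-1/2}\le0.26$. For independent $X\sim D$ and
$J\sim G$, we obtain
\[
 \P(X\in\mathcal V,\ X+J\in\mathcal V)\ge1-2(0.11)-0.26=0.52.
\]
On the other hand, fix $J\ne0$. If $J=z_{I'}-z_I$, then linear independence
shows that the nonempty set $I\setminus I'$ is determined by $J$. The event
above therefore forces $X\in\mathcal V_t$ for some $t$ that depends only on
$J$. Its probability is at most $0.11$, a contradiction.
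\end{proof}

\section{Proof of Lemma~\ref{lem:w2}}\label{app:w2}

\begin{proof}
After restricting to the span of the $v_i$ and rotating, we may assume
$H=\operatorname{diag}(\kappa_1,\dots,\kappa_d)$ with all $\kappa_j>0$. We may
also assume that all $v_i$ are nonzero. The vectors $w_i=H^{-1/2}v_i$ satisfy
$\sum_iw_iw_i^T=I_d$. Let $R=\sum_i\eps_iw_i$. We construct a standard
Gaussian vector $G$ with $\sum_j\kappa_j\E(R_j-G_j)^2\le166d$.

Let $B$ be an independent standard Brownian motion in $\R^d$. Put
\[
 s_j(t)=\min\{t,\kappa_j\},\qquad Q(t)=\operatorname{diag}(s_j(t)),\qquad
 \beta_j(t)=B_j(s_j(t)),\qquad O(t)=Q(t)R+\beta(t).
\]
Let $\mathcal F_t$ be the filtration of the observation $O$, and let
\[
 m(t)=\E[R\mid\mathcal F_t],\qquad
 \zeta_j(t)=m_j(t)-\frac{O_j(t)}{1+s_j(t)}
 =\frac{\E[R_j-\beta_j(t)\mid\mathcal F_t]}{1+s_j(t)}.
\]

We first bound $\zeta$ at a fixed time $t$. Let
\[
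 h_i=\ip{w_i}{Qw_i}\le\min\{t|w_i|^2,1\},\qquad
 \xi_i=\ip{w_i}\beta\sim\mathcal N(0,h_i),\qquad \eta_i=h_i\eps_i+\xi_i.
\]
Then $H^{1/2}(R-\beta)=\sum_iv_i(\eps_i-\xi_i)$. Given $\mathcal F_t$, the law
of the signs is proportional to $\exp(\ip RO-\frac12\ip R{QR})$. Given also
$(\eps_l)_{l\ne i}$, the variable
$\eta_i=\ip{w_i}O-\sum_{l\ne i}\eps_l\ip{w_i}{Qw_l}$ is known, and $\eps_i$
has conditional mean $\tanh\eta_i$. Since
$\eps_i-\xi_i=(1+h_i)\eps_i-\eta_i$, we get
\[
 \E[\eps_i-\xi_i\mid\mathcal F_t]=\E[f_i(\eta_i)\mid\mathcal F_t],\qquad
 f_i(x)=(1+h_i)\tanh x-x.
\]
By Jensen's inequality,
\begin{equation}\label{eq:zeta}
 \sum\nolimits_j\kappa_j(1+s_j(t))^2\,\E\zeta_j(t)^2
 \le\E\big|{\textstyle\sum_iv_if_i(\eta_i)}\big|^2.
\end{equation}

We have $|f_i(x)|\le h_i|x|+|x|^3/3$ and $f_i'(x)^2\le h_i^2+4x^4$. Also
$\E\eta_i^2\le2h_i$ and $\E\eta_i^4\le10h_i^2$. Since $f_i$ is odd,
$\E[f_i(\eta_i)\mid\eps]=\eps_ib_i$ with a constant $|b_i|\le4h_i$. So the
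conditional mean of the sum in \eqref{eq:zeta}, given the signs, has second
moment at most $16\sum_ih_i^2$. For the conditional variance, write
$\beta=Q^{1/2}Z_{I_d}$ and use the Gaussian Poincar\'e inequality. Since
$\|Q\|\le t$ and $\sum_iw_iw_i^T=I_d$, the Jacobian satisfies
\[
 \E\big\|{\textstyle\sum_if_i'(\eta_i)v_iw_i^TQ^{1/2}}\big\|_{\mathrm F}^2
 \le t\sum\nolimits_i|v_i|^2\,\E f_i'(\eta_i)^2\le41t\sum\nolimits_ih_i^2.
\]
Hence \eqref{eq:zeta} is at most $41(1+t)\sum_ih_i^2$. As $s_j(t)=t$ for
$t\le\kappa_j$, this gives
\begin{equation}\label{eq:zetaint}
 \sum_j\kappa_j\int_0^{\kappa_j}\frac{\E\zeta_j(t)^2}{1+t}\,dt
 \le41\sum_i\int_0^\infty\frac{\min\{t|w_i|^2,1\}^2}{t^2}\,dt
 =82\sum_i|w_i|^2=82d.
\end{equation}

We now build the coupling. The innovations
$N_j(t)=O_j(t)-\int_0^{s_j(t)}m_j(u)\,du$ are continuous
$\mathcal F_t$-martingales. Their quadratic variations are $s_j(t)$ and their
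cross variations vanish. So the variables
$G_j'=\int_0^{\kappa_j}(1+t)^{-1}dN_j(t)$ are independent centered Gaussians
with variances $1-(1+\kappa_j)^{-1}$. Adding independent centered Gaussians
with variances $(1+\kappa_j)^{-1}$ gives a standard Gaussian vector $G$.

Fix $j$ and let $t\le\kappa_j$. Since
$d\big(O_j/(1+t)\big)=(dN_j+\zeta_j\,dt)/(1+t)$, the martingale
$E(t)=m_j(t)-\int_0^t(1+u)^{-1}dN_j(u)$ satisfies
\[
 E(t)=\zeta_j(t)+I(t),\qquad I(t)=\int_0^t\frac{\zeta_j(u)}{1+u}\,du.
\]
The martingale property gives
\[
 \E[E(\kappa_j)I(\kappa_j)]
 =\int_0^{\kappa_j}\frac{\E[E(t)\zeta_j(t)]}{1+t}\,dt
 =\int_0^{\kappa_j}\frac{\E\zeta_j(t)^2}{1+t}\,dt+\tfrac12\E I(\kappa_j)^2.
\]
Expanding $\zeta_j(\kappa_j)^2=(E(\kappa_j)-I(\kappa_j))^2$ yields
\[
 \E E(\kappa_j)^2=\E\zeta_j(\kappa_j)^2
 +2\int_0^{\kappa_j}\frac{\E\zeta_j(t)^2}{1+t}\,dt.
\]
The variable $R_j-m_j(\kappa_j)$ is orthogonal to both $E(\kappa_j)$ and
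$\zeta_j(\kappa_j)$. In particular,
\[
 \E\big(R_j-m_j(\kappa_j)\big)^2+\E\zeta_j(\kappa_j)^2
 =\E\Big(R_j-\frac{O_j(\kappa_j)}{1+\kappa_j}\Big)^2=\frac1{1+\kappa_j}.
\]
Since $R_j-G_j'=(R_j-m_j(\kappa_j))+E(\kappa_j)$, we conclude that
\[
 \E(R_j-G_j)^2=\frac2{1+\kappa_j}
 +2\int_0^{\kappa_j}\frac{\E\zeta_j(t)^2}{1+t}\,dt.
\]
Multiplying by $\kappa_j$, summing, and using \eqref{eq:zetaint} gives
$\E|H^{1/2}(R-G)|^2\le166d<13^2d$.
\end{proof}

\end{document}
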